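\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\bbO}{{\mathbb O}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\hG}{{\hat G}}
\newcommand{\hM}{{\hat M}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fz}{{\mathfrak z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
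\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Ad}{\mathrm{Ad}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\title{The Local Langlands Correspondence for $G_2$ over $\Z[1/p]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the local Langlands correspondence of Gan and Savin for a $p$-adic group $G_2(F)$ commutes with all automorphisms of $\C$, and that on generic representations it comes from an isomorphism of rings over $\Z[1/p]$. This gives a correspondence for generic representations in families and modulo $\ell$, for every $p$ and every prime $\ell\ne p$.
\end{abstract}

\maketitle

\section{\bf Introduction}

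Let $F$ be a finite extension of $\Q_p$, with Weil group $W_F$ and residue field of order $q$. Put $G=G_2(F)$, and let $\hG$ be the split group of type $G_2$ over $\Z$. Gan and Savin \cite{GS2} constructed a surjection with finite fibers
\[ \cL:\Irr(G)\longrightarrow \Phi(G) \]
from irreducible smooth complex representations of $G$ to conjugacy classes of L-parameters $\phi:W_F\times\SL_2(\C)\to\hG(\C)$. They also gave a bijection $\pi\mapsto\rho_\pi$ from $\cL^{-1}(\phi)$ to the set of irreducible representations of the component group $S_\phi$, apart from an exception for $p=3$ which Takanashi \cite{T2} has since removed.

Representations of $G$ and homomorphisms to $\hG$ make sense over any ring in which $p$ is invertible. One may therefore ask whether $\cL$ respects Galois conjugation, congruences and deformations. For $\GL_n$, the strongest result of this kind is the local Langlands correspondence in families, conjectured by Emerton and Helm and proved by Helm and Moss \cite{HM}. Dat, Helm, Kurinczuk and Moss \cite{DHKM2} formulated it for quasi-split groups, and proved it for a class of classical groups after inverting finitely many primes. In this paper we treat $G_2$, inverting only $p$.

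\subsection{\bf The main result}
Let $P_F\subset I_F\subset W_F$ be the wild inertia and inertia groups. Choose a Frobenius element $f$ and a lift $s\in I_F$ of a topological generator of $I_F/P_F$, so that $fsf^{-1}\in P_Fs^q$. Let $W^0$ be the group generated by $P_F$, $s$ and $f$. Following \cite{DHKM1}, let $X$ be the $\Z[1/p]$-scheme of homomorphisms $W^0\to\hG$ which are trivial on an open subgroup of $P_F$, and set
\[ \cR=\cO(X)^{\hG}. \]
An L-parameter $\phi$ gives a point $\phi^{ss}\in X(\C)$, where $\phi^{ss}(w)=\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.

On the other side, let $B=TU$ be a Borel subgroup of $G$. It acts by affine transformations on $U/[U,U]=F\times F$. If $\mathcal S_0\subset C_c^\infty(F,\Z[1/p])$ denotes the functions of integral zero, we set
\[ \cW=\ind_B^G(\mathcal S_0\otimes\mathcal S_0). \]
Once the $p$-power roots of unity are adjoined, the Fourier transform identifies $\cW$ with the Gelfand--Graev representation $\ind_U^G\psi$. An irreducible representation $\pi$, over any field, is called generic if $\Hom_G(\cW,\pi)\neq0$.

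\vskip 10pt
\noindent{\bf \underline{Main Theorem}}
\vskip 5pt

For every $p$, there is a unique isomorphism of rings
\[ \cL^*:\cR\longrightarrow \End_{\Z[1/p][G]}(\cW) \]
such that $\cL^*(r)$ acts on $\Hom_G(\cW,\pi)$ by the scalar $r(\cL(\pi)^{ss})$ for all generic $\pi\in\Irr(G)$. In addition, the following hold.

\begin{itemize}
\item[(i)] (Conjugation) For all $a\in\Aut(\C)$ and all $\pi\in\Irr(G)$, generic or not,
\[ (\cL({}^a\pi),\rho_{{}^a\pi})=({}^a\cL(\pi),{}^a\rho_\pi). \]
Thus $\pi$ and its enhanced L-parameter have the same field of rationality.
\vskip 5pt

\item[(ii)] (Fields) Let $K$ be an algebraically closed field of characteristic different from $p$. Then $\cL^*$ induces a bijection $\cL_K$ from the irreducible generic $K$-representations of $G$ to the conjugacy classes of smooth completely reducible homomorphisms $W_F\to\hG(K)$.
\vskip 5pt

\item[(iii)] (Congruences) Let $\ell\ne p$, and let $\pi$ be an integral irreducible generic representation over $\overline\Q_\ell$. Its reduction has exactly one generic constituent $\bar\pi$, and $\cL_{\overline{\mathbb F}_\ell}(\bar\pi)$ is the reduction of the point $\cL_{\overline\Q_\ell}(\pi)$ of $\Spec\cR$. In particular, $\bar\pi_1\cong\bar\pi_2$ if and only if the parameters of $\pi_1$ and $\pi_2$ are congruent.
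\vskip 5pt

\item[(iv)] (Families) Let $A$ be a $\overline\Z[1/p]$-algebra and $\rho\in X(A)$. Then $\pi(\rho)=\cW\otimes_{\cR,\rho}A$ is a finitely generated $A[G]$-module, and $\Hom_G(\cW,\pi(\rho))$ is free of rank one over $A$. The fiber of $\pi(\rho)$ at a geometric point $x$ has a unique irreducible quotient, which corresponds under (ii) to the semisimplification of $\rho_x$.
\end{itemize}
\vskip 5pt

The primes $\ell$ dividing $|G_2(\mathbb F_q)|$ are allowed, including $2$ and $3$. So are the residue characteristics $2$ and $3$, where the tame constructions of supercuspidal representations are not exhaustive.

\subsection{\bf Construction of $\cL^*$}
An element $r\in\cR$ defines, through $\cL$, an element $z_r$ of the complex Bernstein center. We must show that $z_r$ preserves $\cW$. For this we embed the problem in a space of automorphic forms on a definite form of $G_2$, all of which lift to $\PGSp_6$. An auxiliary supercuspidal component forces their Galois representations to take values in the points of $\hG$ over the Hecke algebra. Local-global compatibility then turns $z_r$ into an integral Hecke operator. This is done in \S\ref{S:integral}. The traces of these Galois representations would not be enough, since the invariants coming from $\GL_7$ need not generate $\cR$ (Proposition \ref{P:traces}).

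\subsection{\bf Surjectivity of $\cL^*$}
Let $e$ be an endomorphism of $\cW$. By the theorem of Helm and Moss for $\GL_2$, it is integral on the parameters which factor through a proper Levi subgroup. In \S\ref{S:surj} we subtract explicit invariants from $e$ until it is constant on Bernstein components. The Plancherel measure is an integral trace on $\End(\cW)$, and we compute the mass of each component in \S\ref{S:plancherel}. Up to a unit, this mass is the inverse of the Jacobian of a finite complete intersection (\S\ref{S:charts}). The ring of that complete intersection is therefore a self-dual lattice, and must contain $e$.

\subsection{\bf Earlier work and further remarks}
\begin{itemize}
\item Harris, Khare and Thorne \cite{HKT} parametrized the generic supercuspidal representations of $G$, and Aubert and Xu \cite{AX} gave an explicit correspondence for $p\geq5$. Takanashi \cite{T1,T2} proved the endoscopic character identities and the formal degree conjecture for $\cL$. All these results concern complex coefficients. We use those of Takanashi in \S\ref{S:plancherel} and \S\ref{S:aut}.
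\vskip 5pt

\item Fargues and Scholze \cite{FS} construct a map from $\cR$ to the $\ell$-adic integral Bernstein center. We do not use it or compare it with $\cL^*$. For other recent work on families, see Girsch--Kurinczuk \cite{GK} on local transfer and Dat--Fintzen \cite{DF} on tame groups.
\vskip 5pt

\item Several ideas below have precedents. Symmetrizing forms on Gelfand--Graev endomorphism rings of finite groups were used by Bonnaf\'e--Kessar \cite{BK} and Li--Shotton \cite{LS}. The separation of an invariant into an inertial part and a part seen by Levi subgroups appears in Helm's work on $\GL_n$ \cite{H2}. The comparison of a congruence number with a Jacobian is in the spirit of Wiles's numerical criterion. The descent of a Galois representation to its ring of traces goes back to Carayol and Serre.
\vskip 5pt

\item Like \cite{GS2}, this paper relies on Arthur's classification \cite{A}. The preprint \cite{T2} assumes the twisted weighted fundamental lemma, for which it refers to recent manuscripts of Halleck-Dub\'e. Our results inherit these dependencies.
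\vskip 5pt

\item The conjecture of \cite{DHKM2} also predicts that $z_r$ lies in the center of the category of \emph{all} smooth $\Z[1/p][G]$-modules. We do not prove this; Proposition \ref{P:integral} records what we obtain in that direction. For this reason, parts (ii)--(iv) are limited to generic representations.
\end{itemize}

\section{\bf Parameters and the Gelfand--Graev Representation}\label{S:prelim}

Until the end of \S\ref{S:surj}, we fix a prime $\ell\ne p$ and an isomorphism $\C\cong\overline\Q_\ell$, and regard $\Lambda=\overline\Z_\ell$ as a subring of $\C$. A \emph{unit} is a unit of $\Lambda$. We write $\std$ for the $7$-dimensional representation of $\hG$.

\subsection{\bf Results of Gan--Savin and Takanashi}
We need the following properties of $\cL$, from \cite[Main Theorem and \S\S2--3]{GS2} and \cite[\S1 and \S3.5]{GS1}.

\begin{thm}\label{T:GS}
(a) The map $\cL$ matches discrete series with discrete parameters, and is compatible with tempered induction and the Langlands classification. A tempered packet has one generic member, for which $\rho_\pi$ is trivial. A non-discrete packet has at most two members, and only one if it is not tempered.

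(b) The map $\cL$ is a bijection from generic supercuspidal representations to discrete parameters trivial on $\SL_2$. If $\pi$ has cuspidal support $(M,\tau)$ with $M\neq G$, then $\cL(\pi)^{ss}$ is the parameter of $\tau$.

(c) If the theta lift $\theta(\pi)$ to $\PGSp_6$ is nonzero, its constituents under $\Sp_6$ have parameter $\std\circ\cL(\pi)$. If $\pi$ is generic supercuspidal and $\std\circ\cL(\pi)$ has no trivial summand, then the big theta lift $\Theta(\pi)$ is irreducible and supercuspidal.

(d) Parameters which are conjugate in $\GL_7(\C)$ are conjugate in $\hG(\C)$.
\end{thm}

Part (d) is due to Griess and Larsen. We take $\gamma$-factors with respect to an additive character of conductor $\cO_F$, and Haar measures given by Chevalley bases. Thus $G_2(\cO_F)$ has volume $(1-q^{-2})(1-q^{-6})$, and open pro-$p$ subgroups have volume in $p^{\Z}$.

\begin{thm}[\cite{T1,T2}]\label{T:Tak}
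Let $\phi$ be a discrete parameter.

(a) The generic member of $\cL^{-1}(\phi)$ has formal degree $|\gamma(0,\Ad\circ\phi)|/|S_\phi|$.

(b) For $1\neq t\in S_\phi$, the virtual character $\sum_{\pi\in\cL^{-1}(\phi)}\tr\rho_\pi(t)\,\pi$ is the transfer of the stable character attached to $\phi$ on the endoscopic group defined by $t$. This group is the split $\SO_4$ or $\PGL_3$.
\end{thm}

\subsection{\bf The moduli space}\label{SS:moduli}
We recall some results of \cite[\S\S2--4]{DHKM1}. The scheme $X$ is a disjoint union of affine schemes of finite type, and it is flat and reduced. Over an algebraically closed field, its closed orbits are those of the restrictions of smooth completely reducible homomorphisms on $W_F$. We call these \emph{semisimple parameters}. It follows that
\[ R=\cO(X_\Lambda)^{\hG} \]
is a ring of functions on the set $\Phi^{ss}$ of classes of complex semisimple parameters. The same statements hold for the spaces of parameters of other reductive groups.

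Let $\phi$ be a complex semisimple parameter, $Z$ the centralizer of $\phi(I_F)$, and $\sF=\phi(f)$. The \emph{component} of $\phi$ is the conjugacy class of the pair $(\phi|_{I_F},Z^\circ\sF)$. If $S$ is a maximal torus of the centralizer of $\phi$, every semisimple element of $Z^\circ\sF$ is $Z^\circ$-conjugate to an element of $S\sF$. Hence a component consists of the unramified twists of one discrete parameter of a Levi subgroup.

To the component $x$ of $\phi$ we attach two numbers:
\begin{equation}\label{E:aJ}
a(x)=|\pi_0(Z)^{\sF}|,\qquad J(x)=\prod_i(1-\eta_iq^{d_i}).
\end{equation}
Here the $d_i$ are the degrees of the basic $Z^\circ$-invariant polynomials on $\fz=\mathrm{Lie}\,Z$, and the $\eta_i$ are the eigenvalues of $\sF$ on them. In each degree the $\eta_i$ are roots of unity, and they are stable under inversion.

\subsection{\bf The ring $E$}
By Theorem \ref{T:GS}(b), $\Phi^{ss}$ is in bijection with the set of generic cuspidal supports, and its components are the generic Bernstein components. By Bushnell--Henniart \cite{BH}, $\End_G(\cW_\C)$ is the product of the centers of these components. It is thus the ring of functions on $\Phi^{ss}$ which are regular under unramified twisting. The subring
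\[ E=\End_{\Lambda[G]}(\cW_\Lambda) \]
consists of those which preserve the $\Lambda$-valued functions in $\ind_U^G\psi$. The summands of $\cW\otimes\overline\Z[1/p]$ of bounded depth are finitely generated and projective \cite[Cor.~5.12]{DHKM2}. Most of the paper is devoted to:

\begin{thm}\label{T:ell}
One has $R=E$, as rings of functions on $\Phi^{ss}$.
\end{thm}

For $\GL_n$ in place of $G$, this is the theorem of Helm and Moss \cite{H1,HM}. Let $X_{\hM}\subset X_\Lambda$ be the space of parameters valued in a Levi subgroup $\hM$.

\begin{lemma}\label{L:levi}
If $e\in E$ and $\hM\ne\hG$, then the restriction of $e$ to $X_{\hM}$ lies in $\cO(X_{\hM})^{\hM}$.
\end{lemma}

\begin{proof}
We may assume that $\hM$ is dual to a standard Levi subgroup $M$, which is $\GL_2$ or $\GL_1^2$. Let $\bar N$ be the unipotent radical opposite to the standard one. Integration over $\bar N$, normalized by the modulus character, identifies the Jacquet module of $\cW_\C$ with the Gelfand--Graev representation of $M$ \cite[Thm.~2.2]{BH}. It takes $\Lambda$-valued functions onto $\Lambda$-valued functions, as one sees from functions supported in the big cell. So the restriction of $e$ to $M$ preserves the integral Gelfand--Graev representation of $M$, and the theorem of Helm and Moss applies.
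\end{proof}

\subsection{\bf Octonions}
We realize $\hG$ as the automorphism group of the split octonions $\bbO$ over $\Z$. These have a basis $\epsilon_1,\epsilon_2,u_1,u_2,u_3,v_1,v_2,v_3$, whose nonzero products are
\begin{gather*}
\epsilon_i^2=\epsilon_i,\quad \epsilon_1u_i=u_i\epsilon_2=u_i,\quad \epsilon_2v_i=v_i\epsilon_1=v_i,\quad u_iv_i=\epsilon_1,\quad v_iu_i=\epsilon_2,\\
u_iu_j=\pm v_k,\quad v_iv_j=\pm u_k\qquad(\{i,j,k\}=\{1,2,3\}).
\end{gather*}
The maximal torus acts on $u_i$ by $t_i$ and on $v_i$ by $t_i^{-1}$, where $t_1t_2t_3=1$. We take $t_1$ and $t_1t_3^{-1}$ as fundamental weights. Let $V_6$ be the span of the $u_i$ and $v_i$. The octonions of trace zero are $\bbO_0=V_6\oplus\Z h$, where $h=\epsilon_1-\epsilon_2$.

The bilinear form attached to the norm $N$ is perfect. So the multiplication $\mathrm m:\bbO\otimes\bbO\to\bbO$ has an adjoint $\mathrm m^*$. For $t,t'$ in the torus and a basis vector $b$, we have
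\begin{equation}\label{E:mm}
\mathrm m\,(t\otimes t')\,\mathrm m^*(b)=\Big(\sum_{b'b''=\pm b}\chi_{b'}(t)\chi_{b''}(t')\Big)\, b,
\end{equation}
where $\chi_{b'}$ is the weight of the basis vector $b'$. Indeed, if $\vee$ denotes the dual basis, the coefficient of the term $(b',b'')$ is $(b'b'',b'^\vee b''^\vee)=1-(b'b''^\vee,b'^\vee b'')$, by the linearized composition law. The table shows that $b'b''^\vee=0$ whenever $b'b''\ne0$.

For $g\in\hG$ and $x\in V_6$, write $gx=A(g)x+c(x)h$ with $A(g)\in\End(V_6)$.

\begin{lemma}\label{L:entries}
The ring $\cO(\hG)$ is generated over $\Z$ by the entries of $A$.
\end{lemma}

\begin{proof}
Since $V_6$ generates $\bbO$, the ring is generated by the entries of $A$ and $c$. As $c(x)^2=N(Ax)-N(x)$, the morphism $A$ is finite. By Nakayama's lemma, it suffices to prove that $A$ is a closed immersion over each prime field. Every basis vector $x$ of $V_6$ is, up to sign, a product $x'x''$ of two others.

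In characteristic different from $2$, compare the $\epsilon_i$-coordinates in $g(x'x'')=(gx')(gx'')$. One finds that $2c(x'x'')$ is the difference of the two $\epsilon_i$-coordinates of $(Ax')(Ax'')$. So $c$ is a polynomial in $A$.

In characteristic $2$ we have $h=1$, and $A$ is a homomorphism. If $A(g)=1$ for a point $g$ over any $\mathbb F_2$-algebra, the $V_6$-part of the same identity reads $c(x')x''+c(x'')x'=0$. Hence $c=0$, and the scheme-theoretic kernel of $A$ is trivial.
\end{proof}

\section{\bf Integrality}\label{S:integral}

By Theorem \ref{T:GS}(b), each $r\in R$ defines an element $z_r$ of the complex Bernstein center of $G$, acting on every $\pi\in\Irr(G)$ by $r(\cL(\pi)^{ss})$. Put $Y=\bbO_0\times\bbO_0$. In this section we prove:

\begin{prop}\label{P:integral}
The element $z_r$ preserves $C_c^\infty(Y(F),\Lambda)$ and $\cW_\Lambda$. In particular $R\subset E$.
\end{prop}

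\subsection{\bf A degenerate orbit}\label{SS:orbit}
The statement for $\cW_\Lambda$ follows from the one for $Y$. Let $U'$ be the stabilizer in $G$ of $(v_3,v_2)\in Y(F)$. It fixes $u_1=\pm v_2v_3$ and $v_3$, so it lies in $U$. The two simple root coordinates of an element of $U$ are detected by its action on $v_3$ and $v_2$, so $\psi$ is trivial on $U'$.

The orbit $G/U'$ is locally closed. Hence every function in $C_c^\infty(G/U',\Lambda)$ extends to one in $C_c^\infty(Y(F),\Lambda)$ which vanishes on the boundary of the orbit. Integration against $\psi$ over $U/U'$ maps $C_c^\infty(G/U',\Lambda)$ onto $\cW_\Lambda$. Thus $\cW_\Lambda$ is a subquotient of $C_c^\infty(Y(F),\Lambda)$, compatibly with extension of scalars to $\C$, and our claim follows.

\subsection{\bf An auxiliary place}\label{SS:aux}
Let $k$ be a totally real field with a place $v$ such that $k_v=F$. Let $\mathbf G$ be the automorphism group of the totally definite octonion algebra over $k$. It is compact at the real places and split at the finite ones. We also write $Y$ for the space of pairs of trace zero elements of this algebra.

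Choose a prime $n\equiv1\bmod6$, different from $\ell$ and unramified in $k$. By Chebotarev's theorem there is a place $u\nmid n\ell p$ whose residue cardinality $q_u$ has order $6$ modulo $n$. Let $w_c\in\hG(\Lambda)$ lift a Coxeter element. It acts on the $n$-torsion of the maximal torus with characteristic polynomial $x^2-x+1$. So there is a $t$ of order $n$ with $w_ctw_c^{-1}=t^{q_u}$, and the pair $(t,w_c)$ defines a tame discrete parameter
\[ \phi_u:W_{k_u}\longrightarrow\hG(\Lambda). \]
The six eigenvalues of $t$ on $V_6$ are distinct nontrivial $n$-th roots of unity, and $w_c$ permutes the six eigenlines cyclically. As $n$ is a unit, we conclude that
\begin{equation}\label{E:span}
\text{the $\Lambda$-span of $\phi_u(W_{k_u})$ in $\End(\bbO_\Lambda)$ contains $\End(V_{6,\Lambda})$.}
\end{equation}
Moreover $\std\circ\phi_u=V_6\oplus\eta$, where $V_6$ is irreducible and $\eta$ is the unramified quadratic character. Let $\pi_u$ be the generic supercuspidal representation with parameter $\phi_u$.

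\subsection{\bf Galois representations}
For a quaternion subalgebra $D$ of the definite octonions, let $\mathbf G_D$ be its pointwise stabilizer.

\begin{lemma}\label{L:galois}
Let $\Pi\subset C^\infty(\mathbf G(k)\backslash\mathbf G(\A_f))$ be irreducible, with $\Pi_u\cong\pi_u$ and with a nonzero $\mathbf G_D$-period. There is a continuous homomorphism $\rho_\Pi:\mathrm{Gal}(\bar k/k)\to\hG(\overline\Q_\ell)$ such that $\rho_\Pi|_{W_{k_w}}$ has semisimplification $\cL(\Pi_w)^{ss}$ for all finite $w\nmid\ell$, and such that $\rho_\Pi|_{W_{k_u}}$ is equal to $\phi_u$.
\end{lemma}

\begin{proof}
We adapt \cite[\S3.3]{GS2}. Because of the nonzero period, the global theta lift of $\Pi$ to $\PGSp_6$ is nonzero; see \cite[Ch.~5, Prop.~4.5]{GrS} and \cite[Appendix A]{GS2}. It is cuspidal, since $\Theta(\pi_u)$ is supercuspidal. An irreducible summand has component $\theta(\Pi_w)$ at each finite place. At the real places it has the infinitesimal character of the trivial representation \cite[Ch.~3]{GrS}.

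Let $\Psi$ be the Arthur parameter of its restriction to $\Sp_6$ \cite{A}. The members of a local Arthur packet have the same semisimplified parameter as the packet \cite{M}. By Theorem \ref{T:GS}(c), the semisimplified parameter of $\Psi$ at $w$ is therefore $\std\circ\cL(\Pi_w)^{ss}$. Taking $w=u$, we see that $\Psi$ is trivial on the Arthur $\SL_2$. So $\Psi$ is an isobaric sum of self-dual cuspidal representations, each regular algebraic up to twist. These have Galois representations compatible with the local correspondence at all $w\nmid\ell$ \cite{CH}. Let $\rho$ be their sum.

The constituents of $\rho$ have dimension $7$, or $6$ and $1$. They are self-dual, and restriction to $W_{k_u}$ shows that they are orthogonal. By Chebotarev's theorem, every element of the image has the characteristic polynomial of an element of $\hG$. Chenevier \cite{C} shows that a completely reducible subgroup of $\SO_7$ with this property is conjugate into $\hG$, with a list of exceptions in which no constituent has dimension more than $4$. So we may assume that $\rho$ is valued in $\hG$.

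The first assertion now follows from Theorem \ref{T:GS}(d). The prime-to-$\ell$ part of inertia at $u$ separates $V_6$ from $\eta$, so $\rho|_{W_{k_u}}$ is semisimple. We may thus conjugate it to $\phi_u$.
\end{proof}

Let $\Pi_1,\dots,\Pi_N$ be as in the lemma. Let $S$ be a finite set of places containing $u$, $v$, those above $\ell$ and those where some $\Pi_i$ ramifies. For $w\notin S$, the Hecke operator at $w$ with Satake transform $\tr\std$ has coefficients in $\Z[1/q_w]$. Let $\bbT\subset\Lambda^N$ be the $\Lambda$-algebra generated by the eigenvalues of these operators on $(\Pi_i)$.

\begin{lemma}\label{L:hecke}
The homomorphism $\rho=(\rho_{\Pi_i})_i$ takes values in $\hG(\bbT)$.
\end{lemma}

\begin{proof}
The $\Z_\ell$-algebra generated by the eigenvalues is finite over $\Z_\ell$, hence closed. By Chebotarev's theorem it contains $\tr\rho(\gamma)$ for all $\gamma$. For $\delta\in W_{k_u}$ we have $\rho_{\Pi_i}(\gamma\delta)=\rho_{\Pi_i}(\gamma)\phi_u(\delta)$, with $\phi_u$ independent of $i$. By \eqref{E:span}, each entry of $A(\rho(\gamma))$ is then a $\Lambda$-linear combination of traces, and so lies in $\bbT$. Now apply Lemma \ref{L:entries}.
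\end{proof}

The restriction of $\rho$ to $W^0\subset W_{k_v}$ is a point of $X(\bbT)$. Evaluating $r$ there gives an element of $\bbT$ with coordinates $r(\cL(\Pi_{i,v})^{ss})$. In other words:
\begin{equation}\label{E:hecke}
\begin{gathered}
\text{on the vectors of $\textstyle\sum_i\Pi_i$ which are spherical outside $S$,}\\
\text{$z_r$ acts as a Hecke operator with coefficients in $\Lambda$.}
\end{gathered}
\end{equation}

\subsection{\bf Proof of Proposition \ref{P:integral}}
Let $\varphi_v\in C_c^\infty(Y(F),\Lambda)$ and $y_v\in Y(F)$. We must show that $(z_r\varphi_v)(y_v)\in\Lambda$.

By \S\ref{SS:orbit}, the $\pi_u$-isotypic summand of $C_c^\infty(Y(k_u))$ is nonzero. Choose $\varphi_u$ in it, scaled so that it is $\Lambda$-valued and takes the value $1$. By weak approximation there is a linearly independent pair $y\in Y(k)$ with
\[ \varphi_u(y)=1\quad\text{and}\quad (z_r\varphi_v)(y)=(z_r\varphi_v)(y_v). \]
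The pair $y$ generates a quaternion algebra $D$, and its stabilizer is $\mathbf G_D$. The orbit $\mathbf G(k)y$ is bounded at the real places, so it meets each compact subset of $Y(\A_f)$ in a finite set. For $\varphi\in C_c^\infty(Y(\A_f))$ we can therefore form
\[ P(\varphi)(g)=\sum_{y'\in\mathbf G(k)y}\varphi(g^{-1}y'),\qquad g\in\mathbf G(\A_f). \]
The map $P$ is equivariant, and its image is semisimple. Unfolding the Petersson product shows that each irreducible summand of the image has a nonzero $\mathbf G_D$-period.

Take $\varphi=\varphi_v\otimes\varphi_u\otimes\varphi'$, where $\varphi'$ is the characteristic function of a compact open neighborhood of $y$ at the other finite places. Then $P(\varphi)$ is $\Lambda$-valued and lies in a finite sum of representations as in Lemma \ref{L:galois}. By \eqref{E:hecke}, $P(z_r\varphi)=z_rP(\varphi)$ is $\Lambda$-valued. If the neighborhood is small enough, only $y'=y$ contributes to $P(z_r\varphi)(1)$, which is then equal to $(z_r\varphi_v)(y_v)$. \qed

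\section{\bf The Plancherel Measure}\label{S:plancherel}

For $e\in\End_G(\cW_\C)$ supported on finitely many components, let $\mu(e)$ be its integral over the generic tempered spectrum against the Plancherel measure. Let $m(x)$ be the value of $\mu$ on the characteristic function of a component $x$.

\subsection{\bf An integral trace}

\begin{lemma}\label{L:trace}
If $e\in E$ is supported on finitely many components, then $\mu(e)\in\Lambda$.
\end{lemma}

\begin{proof}
We may view $e$ as an endomorphism of a summand of $\cW_\Lambda$ of bounded depth. This summand is finitely generated and projective, hence a direct factor of $(\ind_{K}^G\Lambda)^N$ for an open pro-$p$ subgroup $K$. Extending $e$ by zero gives a matrix over the Hecke algebra of $K$. The sum of its diagonal entries is a function $\varphi\in C_c^\infty(G,\Lambda)$ with
\[ \tr\pi(\varphi)=\tr\big(e\mid\Hom_G(\cW,\pi)\big)\qquad\text{for all }\pi\in\Irr(G). \]
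The Plancherel formula and the uniqueness of Whittaker models give $\mu(e)=\varphi(1)$.
\end{proof}

\subsection{\bf The measure on parameters}
By Harish-Chandra's Plancherel formula and Shahidi's formula for the $\mu$-function \cite{Sh2},
\begin{equation}\label{E:HC}
\mu(e)=\sum_M\frac1{|N_G(M)/M|}\int e(\phi_\tau^{ss})\,\big|\gamma(0,(\fg/\fm)\circ\phi_\tau)\big|\,d\mu_M(\tau).
\end{equation}
Here $M$ runs over the classes of Levi subgroups, $\tau$ over the generic discrete series of $M$, and $\mu_M$ is the Plancherel measure of $M$. The Lie algebras of $\hG$ and $\hM$ are $\fg$ and $\fm$. Shahidi's factors which occur are abelian factors, and standard and symmetric cube factors of $\GL_2$. They agree with the Artin factors; see \cite{Sh1,KS} for the symmetric cube.

We rewrite \eqref{E:HC}. A tempered parameter of $M$ is a pair $(j,\sF)$ with values in a maximal compact subgroup $\hM_c$ of $\hM(\C)$, where $j$ is its restriction to $I_F\times\SU_2$ and $\sF$ is the image of $f$. For fixed $j$, the possible $\sF$ form a torsor under the centralizer of $j$ in $\hM_c$. Let $d\sF$ be the invariant probability measure on it. Decompose $\fm^{j(I_F)}=\bigoplus_{n\ge0}\fm_n\otimes\mathrm{Sym}^n$ under $\SU_2$, and put
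\[ \Delta_\fm(j,\sF)=q^{\kappa/2}\,\frac{\prod_{n\geq1}|\det(1-q^{-n/2}\sF\mid\fm_n)|}{\prod_{n\geq0}|\det(1-q^{-1-n/2}\sF\mid\fm_n)|}. \]
Here $\kappa$ is the conductor of $\fm$, that is, the Artin conductor of $\fm/\fm^{j(I_F)}$ plus $\sum n\dim\fm_n$. Thus $|\gamma(0,\fm)|=\Delta_\fm\cdot|\det(1-\sF\mid\fm_0)|$. Let $\nu_M=\sum_j\Delta_\fm\,d\sF$, summed over the conjugacy classes of $j$.

\begin{lemma}\label{L:weyl}
One has $\mu(e)=\int e(\phi^{ss})\,d\nu_G(\phi)$.
\end{lemma}

\begin{proof}
First, $\nu_M=\mu_M$ on discrete parameters. For $M=T$, both give mass $(1-q^{-1})^{-2}$ to each unramified orbit. For $M=G$, the orbit of a discrete $\sF$ has $d\sF$-volume $|\det(1-\sF\mid\fg_0)|/|S_\phi|$, and we apply Theorem \ref{T:Tak}(a).

For $M=\GL_2$, let $d\in\{1,2\}$ be the number of unramified self-twists of $\tau$. The formal degree of $\tau$ is $\frac12|\gamma(0,\mathfrak{sl}_2)|$ by \cite{HII}, and the unramified orbit of $\tau$ covers a circle of central characters with degree $2/d$. This orbit therefore has mass $|\gamma(0,\mathfrak{sl}_2)|/(d(1-q^{-1}))$. That equals $\Delta_\fm$, since $\det(1-\sF\mid\fm_0\cap\mathfrak{sl}_2)=d$.

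Outside a set of measure zero, a tempered parameter of $G$ is discrete in some $\hM$ and has connected centralizer $Z(\hM)^\circ$. The conjugation map from $\hG_c\times^{\hM_c}\{\text{discrete parameters of }M\}$ has degree $|N_G(M)/M|$ over such a parameter. Its Jacobian for the measures $d\sF$ is $|\det(1-\sF\mid\fg_0/\fm_0)|$, as in Weyl's integration formula. Since
\[ \Delta_\fg\cdot|\det(1-\sF\mid\fg_0/\fm_0)|=|\gamma(0,\fg/\fm)|\cdot\Delta_\fm, \]
the lemma follows from \eqref{E:HC}.
\end{proof}

\subsection{\bf The mass of a component}

\begin{prop}\label{P:mass}
For every component $x$, one has $m(x)\,a(x)\,J(x)\in\pm q^{\frac12\Z}$.
\end{prop}

\begin{proof}
Use the notation of \eqref{E:aJ}, and put $t=q^{-1}$ and $D=\prod(1-\eta_it^{d_i})$. Then $D\in\pm q^{\Z}J(x)$.

If $\fz=\fg$, then $x$ is the Iwahori component. An irreducible representation in it contains the Steinberg representation of $G_2(\mathbb F_q)$ once if it is generic, and not at all otherwise \cite{BM}. Hence $m(x)=q^6/\mathrm{vol}(G_2(\cO_F))=q^6/D$.

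Suppose that $\fz\ne\fg$. The cosets in $Z\sF/Z^\circ$ which are conjugate to $Z^\circ\sF$ form a proportion $1/a(x)$ of all cosets. By Lemma \ref{L:weyl}, $m(x)\in q^{\frac12\Z}\,\mathcal I/a(x)$, where $\mathcal I$ is the following sum. Its terms are indexed by the $\sF$-stable classes of homomorphisms $\SU_2\to Z^\circ_c$. Each term is the average of $\Delta_\fz$ over the elements of $Z_c^\circ\sF$ which commute with that $\SU_2$.

The sum $\mathcal I$ depends only on $\fz$ and the outer class of $\sF$, and is multiplicative for $\sF$-stable direct sums. The derived algebra of $\fz$ is zero or of type $A_1$, $A_1\times A_1$ or $A_2$. The two factors of $A_1\times A_1$ are not conjugate in $\hG$, so $\sF$ preserves them. It now suffices to show that $D\,\mathcal I$ is a power of $q$ when $\fz$ is abelian, $\mathfrak{sl}_2$ or $\mathfrak{sl}_3$.

The trivial $\SU_2$ contributes $\int\det(1-t\sF\mid\fz)^{-1}d\sF=1/D$, by Molien's formula. This settles the abelian case. For the principal $\SU_2$ the integrand is constant. For the minimal $\SU_2$ in $\mathfrak{sl}_3$, the spaces $\fz_0,\fz_1,\fz_2$ have dimensions $1,2,1$. If $\sF$ is outer, its eigenvalues on them are $-1;\ \pm i;\ 1$. If $\sF$ is inner, they are $1;\ z^{\pm1};\ 1$, with $z$ uniformly distributed on the circle, and we use
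\[ \int_{|z|=1}\frac{|1-t^{1/2}z|^2}{|1-t^{3/2}z|^2}\,\frac{dz}{2\pi iz}=\frac{1+t-2t^2}{1-t^3}. \]
Adding the contributions, we find these values of $D\,\mathcal I$:
\begin{align*}
\mathfrak{sl}_2:&\quad 1+t^{-1}(1-t)=t^{-1},\\
\mathfrak{sl}_3,\ \sF\text{ inner}:&\quad 1+t^{-2}(1+t-2t^2)+t^{-3}(1-t)(1-t^2)=t^{-3},\\
\mathfrak{sl}_3,\ \sF\text{ outer}:&\quad 1+t^{-2}(1-t)+t^{-3}(1-t)(1+t^2)=t^{-3}.\qedhere
\end{align*}
\end{proof}

\section{\bf Charts of the Moduli Space}\label{S:charts}

Let $\Gamma=W^0/P_F=\langle s,f\mid fsf^{-1}=s^q\rangle$. For a split reductive group $H$ over $\Lambda$ with a pinned action of $\Gamma$, let $X_H=Z^1(\Gamma,H)$. We write its points as pairs $(\sigma,\sF)\in Hs\times Hf$ with $\sF\sigma\sF^{-1}=\sigma^q$. Let $\Sigma_H$ be the finite set of its components in the sense of \S\ref{SS:moduli}. For $x\in\Sigma_H$, we define $a_H(x)$ and $J(x)$ by \eqref{E:aJ}, using centralizers in $H$.

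\subsection{\bf Removing wild inertia}

\begin{lemma}\label{L:charts}
The ring $R$ is a product of rings $R_c$ with the following description. For each $c$ there are a group $H$ as above, a morphism $X_H\to X_\Lambda$, and a finite $p$-group $\Omega$ acting on $\cO(X_H)^H$ and on $\Sigma_H$, such that:
\begin{itemize}
\item[(a)] $H$ is a torus, $\GL_2$, $\SL_2$, $\SL_2\times\SL_2$, $\SL_3$ or $\hG$;
\item[(b)] $R_c=(\cO(X_H)^H)^\Omega$, and $\Sigma_H/\Omega$ is the set of components supporting $R_c$;
\item[(c)] for $x\in\Sigma_H$ with image $\bar x\in\Sigma_H/\Omega$, the number $m(\bar x)a_H(x)J(x)$ is a unit;
\item[(d)] if $e\in E$, and $L\subset H$ is a $\Gamma$-stable standard Levi subgroup whose center contains a nontrivial torus fixed by $\Gamma$, then $e|_{X_L}\in\cO(X_L)^L$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[\S3]{DHKM1}, $X_\Lambda$ is the disjoint union of the schemes $\hG\times^CX_\xi$. Here $\xi$ runs over the classes of homomorphisms $P_F\to\hG(\Lambda)$ with open kernel, $C$ is the centralizer of $\xi$, and $X_\xi$ is the scheme of extensions of $\xi$ to $W^0$. The group $C$ is smooth, $C^\circ$ is split reductive, and $\pi_0(C)$ is constant. Cut $X_\xi$ into open and closed pieces $X'$ according to the $C^\circ$-cosets of the images of $s$ and $f$. Each nonempty piece has a $\Lambda$-point $\phi_0$, again by \cite[\S3]{DHKM1}. Multiplication by $\phi_0$ identifies $X'$ with $Z^1(\Gamma,C^\circ)$, for the action $\Ad\,\phi_0$. We take one index $c$ for each $C$-orbit of pieces, with $H=C^\circ$ and with $\Omega$ the stabilizer of $X'$ in $\pi_0(C)$.

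Let us determine $C$ when $\xi\neq1$. The $p$-group $\xi(P_F)$ has a central element $z$ of order $p$, and both $\xi(P_F)$ and $C$ lie in $Z_{\hG}(z)$. If $p$ is odd, $Z_{\hG}(z)$ is a torus, $\GL_2$, or $\SL_3$ with $p=3$. By Schur's lemma, $C$ is a torus or $\GL_2$, or else $p=3$ and $C$ is $\SL_3$ or $\mu_3$. If $p=2$, then $Z_{\hG}(z)=\SO_4=(\SL_2\times\SL_2)/\mu_2$. The centralizer of a finite $2$-group in $\PGL_2$ has identity component $\PGL_2$, $\Gm$ or $1$, and its component group is a $2$-group. So $C^\circ$ is $\SO_4$, $\GL_2$, $\SL_2$ or a torus, and $\pi_0(C)$ is a $2$-group.

Next we arrange that $\phi_0$ preserves a pinning, when $H$ is not a torus. Multiply $\phi_0(s)$ and $\phi_0(f)$ by elements of $H(\Lambda)$ so that they do. The relation between them then fails by an element of the center $Z(H)$, which is $1$, $\mu_p$ or $\Gm$. If $s$ acts trivially on $Z(H)$, multiplying $\phi_0(s)$ by $y\in Z(H)$ changes the defect by $y^{\pm1-q}$. Otherwise $q$ is odd, and multiplying $\phi_0(f)$ by $y$ changes it by $y^2$. In either case we can remove the defect.

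If $C^\circ=\SO_4$, then $C$ is connected and $q$ is even. The map $X_{\SL_2\times\SL_2}\to X_{\SO_4}$ is then an \'etale double cover, with covering involution $\sF\mapsto-\sF$. In this case we take $H=\SL_2\times\SL_2$ and let $\Omega$ be the covering group. This proves (a) and (b).

The centralizers of inertia in $H$ and in $\hG$ have the same Lie algebra, and $a(\bar x)/a_H(x)$ is a power of $p$. So (c) follows from Proposition \ref{P:mass}. In (d), the image of $X_L$ lies in $X_{\hM}$, where $\hM$ is the centralizer in $\hG$ of the given torus. So (d) follows from Lemma \ref{L:levi}.
\end{proof}

We call $H$ \emph{elliptic} if its center contains no nontrivial torus fixed by $\Gamma$.

\subsection{\bf A self-dual lattice}
We use a theorem of Tate \cite[Appendix]{MR}. Let $\mathcal B=\Lambda[x_1,\dots,x_n]/(f_1,\dots,f_n)$ be finite and flat over $\Lambda$, with reduced generic fiber; some variables may be inverted. Then $\sum_x b(x)b'(x)/\det(\partial f_i/\partial x_j)(x)$, summed over the complex points, is a perfect $\Lambda$-valued pairing on $\mathcal B$.

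\begin{prop}\label{P:selfdual}
Let $H$ be as in Lemma \ref{L:charts} and elliptic. There is a subring $\mathcal B_H\subset\cO(X_H)^H$ whose elements are constant on components, which is a free $\Lambda$-lattice in $\C^{\Sigma_H}$, and on which
\[ (b,b')\longmapsto\sum_{x\in\Sigma_H}\frac{\pm\, b(x)b'(x)}{a_H(x)J(x)} \]
is a perfect pairing, for suitable signs.
\end{prop}

\begin{proof}
There are four cases.
\vskip 5pt

\noindent(1) \emph{The derived group of $H$ is simply connected and $s$ acts trivially.} Ellipticity is not needed here. The quotient $Q=H/\!/H=T_H/W_H$ is the product of an affine space and a split torus. The map $\sigma\mapsto f^{-1}\sigma^qf$ induces an endomorphism $\Phi$ of $Q$. Let $\Spec\mathcal B_H$ be its fixed scheme, to which $X_H$ maps. Its preimage in $T_H$ is, as a set, the union of the kernels of the isogenies $qf^{-1}-w$, for $w\in W_H$. Hence $\mathcal B_H$ is finite. It is a complete intersection defined over $\Z[1/p]$, so it is flat.

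Centralizers of semisimple elements in $H(\C)$ are connected, by Steinberg's theorem. So $a_H=1$, and the complex points of $\mathcal B_H$ are the elements of $\Sigma_H$. Near such a point, the exponential identifies $Q$ with $\fz/\!/Z$, and $\Phi$ with the map induced by $q\Ad(\sF)^{-1}$. The Jacobian is therefore $\det(1-d\Phi)=J(x)\ne0$, and Tate's theorem applies.
\vskip 5pt

\noindent(2) \emph{$H$ is a torus.} Take $\mathcal B_H=\cO(X_H)^H$. This is the group ring of the characters of $Z^1(\Gamma,H)$ which are trivial on coboundaries, and $\Sigma_H=H^1(\Gamma,H(\C))$. The pairing with constant weight $1/|\Sigma_H|$ is perfect on it. The possible classes of $\sigma$ form the kernel of $f-q$ on the torus $H/(1-s)H$, which has order $|J(x)|$. For each of them, the classes of $\sF$ form a torsor under $H^s/(1-f)H^s$. By ellipticity, this group has order $|\pi_0(H^s)^f|=a_H(x)$. So $|\Sigma_H|=|a_H(x)J(x)|$.
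\vskip 5pt

In the remaining cases $s$ acts nontrivially, so $q$ is odd. Replacing $f$ by $fs$ if necessary, we assume that $f$ acts trivially. We can then regard $\sigma$ as an element of $H\rtimes\Z/2\Z$, and $\sF$ as an element of $H$. Let $T_q$ be the polynomial with $T_q(y+y^{-1})=y^q+y^{-q}$.
\vskip 5pt

\noindent(3) \emph{$H=\SL_3$.} For semisimple $\sigma$, the eigenvalues of $\sigma^2$ are $y,1,y^{-1}$, and $\lambda=\tr\sigma^2-1$ is a coordinate on the complex quotient $Hs/\!/H$. In it, $\Phi$ is $T_q$. Take $\mathcal B_H=\Lambda[\lambda]/(T_q(\lambda)-\lambda)$. Steinberg's theorem still gives connected centralizers, and we conclude as in (1).
\vskip 5pt

\noindent(4) \emph{$H=\GL_2$.} Here $s$ acts by $g\mapsto g/\det g$. Write $\sigma=gs$ and $\delta=\det\sF$. The relation becomes
\[ \delta\,\sF g\sF^{-1}=g^q/(\det g)^{(q-1)/2}. \]
Put $\lambda=(\tr g)^2/\det g$ and $T_q(y)=yP(y^2)$. Taking determinants and traces gives a map to $\cO(X_H)^H$ from
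\[ \mathcal B_H=\Lambda[\lambda,\delta]/\big(\delta^2-1,\ \lambda(P(\lambda)-\delta)\big). \]
Over $\C$ we may assume that $\det g=1$, and $\lambda$ determines the class of a semisimple $\sigma$.

If $\lambda\neq0$, then $Z$ is the centralizer of $g$ in $\SL_2$, which is connected. An element $\sF$ exists exactly when $P(\lambda)=\pm1$, and then $\delta=P(\lambda)$. The Jacobian is $2\delta\lambda P'(\lambda)=\delta T_q'(\tr g)-1$. This is $-J(x)$, by the argument of (1) for the map $g\mapsto\delta g^q$ on $\SL_2$.

If $\lambda=0$, then $Z\cong\mathrm O_2$. There are two components, distinguished by $\delta$, and $a_H=2$. As $g^q=\varepsilon g$ with $\varepsilon=(-1)^{(q-1)/2}$, the element $\sF$ acts on $\fz$ by $\varepsilon\delta$. The Jacobian is $2\delta(P(0)-\delta)=2(\varepsilon\delta q-1)=-a_H(x)J(x)$. Tate's theorem applies again.
\end{proof}

\begin{lemma}\label{L:saturated}
Let $L$ be a split torus, $\GL_2$ or $\SL_2\times\Gm$, with trivial action of $\Gamma$. If $\beta\in\cO(X_L)^L$ is constant on components, then $\beta(\sigma,\sF)=b(\sigma)$ for some $b\in\cO(L)^L$.
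\end{lemma}

\begin{proof}
Let $\mathcal B_L$ be the quotient of $\cO(L)^L$ defined in case (1). Then $\beta$ comes from $\mathcal B_L[1/\ell]$. It suffices to find a section of $X_L\to\Spec\mathcal B_L$ over a faithfully flat cover.

For a torus, take $\sF=1$. Otherwise let $\sigma$ be the universal companion matrix over $\mathcal B_L$, together with the $\Gm$-coordinate if there is one. Then $\sigma^q$ has the same characteristic polynomial as $\sigma$. It is non-scalar at every closed point, since $q$ is invertible. As $\mathcal B_L$ is a product of local rings, $\sigma^q$ is conjugate to $\sigma$ by some $\sF\in\GL_2(\mathcal B_L)$. For $\SL_2\times\Gm$, adjoin a square root of $\det\sF$ and rescale.
\end{proof}

\section{\bf Surjectivity}\label{S:surj}

\subsection{\bf Invariants with a given leading term}
In this subsection $H$ is $\SL_2$, $\SL_2\times\SL_2$, $\SL_3$ or $\hG$. Fix a $W_H$-invariant inner product on $X^*(T_H)_\Q$. For a dominant $\nu$, let $L_\nu$ be the standard Levi subgroup whose roots are those orthogonal to $\nu$.

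\begin{lemma}\label{L:leading}
Let $\nu\ne0$ be a dominant weight and $b\in\cO(L_\nu)^{L_\nu}$. There are a representation $V$ of $H$ over $\Lambda$ and a conjugation-equivariant morphism $\alpha:H\to\End(V)$ such that:
\begin{itemize}
\item the weights of $V$ lie in the convex hull of $W_H\nu$, and $V_\nu$ has rank one;
\item for $\sigma\in L_\nu$, the operator $\alpha(\sigma)$ acts on $V_\nu$ by $b(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $V$ with the first property, $V_\nu$ is a full eigenspace of the connected center of $L_\nu$. So any equivariant $\alpha$ acts on it by a class function on $L_\nu$. These functions form a subalgebra of $\cO(L_\nu)^{L_\nu}=\cO(T_H)^{W_\nu}$, and we need a $V$ for which it is everything.

Suppose that $\nu$ is fundamental. If $H\neq\hG$, let $V$ be the standard representation of a simple factor, or its dual. The operators $\sigma^{\pm1}$ and the scalar class functions on $H$ give generators. If $H=\hG$, we must obtain
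\[ \Lambda[t_1^{\pm1},\,t_2^{-1}+t_3^{-1}]\ \text{ for }\nu=t_1,\qquad \Lambda[(t_1t_3^{-1})^{\pm1},\,t_1+t_3^{-1}]\ \text{ for }\nu=t_1t_3^{-1}. \]
In the first case take $V=\bbO$, with the operators $\sigma^{\pm1}$ and $\mathrm m(\sigma\otimes1)\mathrm m^*$. By \eqref{E:mm}, the latter acts on $u_1$ by $1+t_1+t_2^{-1}+t_3^{-1}$. In the second case take $V=\wedge^2\bbO$, whose highest weight vector is $u_1\wedge v_3$, with the operators $\wedge^2\sigma^{\pm1}$ and $\sigma\otimes1+1\otimes\sigma$.

For general $\nu$, take a tensor product of these representations. If $\nu$ is a multiple of one fundamental weight, the ring to be generated is unchanged. Otherwise $\nu$ is regular. We then obtain both fundamental weights and their inverses, which generate $\cO(T_H)$.
\end{proof}

\subsection{\bf Reduction to locally constant functions}

\begin{prop}\label{P:reduce}
Let $H$ be as in Lemma \ref{L:charts} and elliptic. Let $e$ be an $H$-invariant function on the semisimple points of $X_H(\C)$. Assume that $e|_{X_L}\in\cO(X_L)^L$ for every proper $\Gamma$-stable standard Levi subgroup $L$. Then $e-r$ is constant on components for some $r\in\cO(X_H)^H$.
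\end{prop}

\begin{proof}
The torus $(Z(L)^\Gamma)^\circ$ acts on $X_L$ by multiplying $\sF$, and this grades $\cO(X_L)^L$. By \S\ref{SS:moduli}, a function is constant on components if all its restrictions to the $X_L$ have degree zero. If $H$ is a torus, there is nothing to prove.
\vskip 5pt

\noindent\emph{Nontrivial action of $\Gamma$.} Here $H$ is $\GL_2$ or $\SL_3$, and the only $L$ is $T_H$. Let $\Gamma'$ be the kernel of the action, and $\omega$ the highest weight of the standard representation of $H$. Then $\omega$ and its conjugate form a basis of $X^*(T_H)$. By Shapiro's lemma, $\cO(X_{T_H})^{T_H}$ is spanned over $\Lambda$ by the functions
\[ [w]:\rho\longmapsto\omega(\rho(w)),\qquad w\in\Gamma'. \]
The degree of $[w]$ is the exponent $d(w)$ of $f$ in $w$. The invariant $\rho\mapsto\tr\rho(w)$ on $X_H$ restricts to $[w]$ plus terms of degrees $0$ and $-d(w)$. Subtracting a combination of these invariants, we may assume that $e|_{X_{T_H}}$ has no terms of positive degree. The longest Weyl element reverses degrees, so there are no terms of negative degree either.
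\vskip 5pt

\noindent\emph{Trivial action of $\Gamma$.} Now $H$ is one of the groups of Lemma \ref{L:leading}. Identify $X^*(Z(L)^\circ)_\Q$ with $X^*(L)_\Q\subset X^*(T_H)_\Q$. Call $\nu$ an \emph{exponent} of $e$ if, for some proper $L$, the part of $e|_{X_L}$ of degree $\nu$ is nonzero. There are finitely many exponents, and they lie in $\frac12X^*(T_H)$.

Suppose that $\nu\neq0$ is an exponent of maximal length, occurring on $L$. Conjugating by $W_H$, we may assume that $\nu$ is dominant and that $L\subset L_\nu$ is standard. Let $\beta$ be the part of $e|_{X_{L_\nu}}$ of degree $\nu$. On any $X_{L'}$ with $L'\subset L_\nu$, it restricts to the sum of the parts of $e$ of degree $\nu+\nu'$, with $\nu'$ orthogonal to $X^*(L_\nu)$. By maximality, only $\nu'=0$ occurs. Thus $\beta\ne0$, and $\beta|_{X_{T_H}}$ is homogeneous of degree $\nu$.

We claim that $\nu\in X^*(L_\nu)$. This is automatic unless $L_\nu\cong\GL_2$, and is clear if $\beta|_{X_{T_H}}\neq0$. In the remaining case, $\beta$ is nonzero at an irreducible tame parameter $(\sigma,\sF)$ of $\GL_2$. Such a parameter is conjugate to $(\sigma,-\sF)$. So $\nu(-1)=1$, which proves the claim.

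The function $\beta/\nu(\sF)$ lies in $\cO(X_{L_\nu})^{L_\nu}$ and is constant on components. By Lemma \ref{L:saturated}, $\beta=b(\sigma)\nu(\sF)$ with $b\in\cO(L_\nu)^{L_\nu}$. Choose $V$ and $\alpha$ as in Lemma \ref{L:leading}, and put
\[ r(\sigma,\sF)=\tr\big(\alpha(\sigma)\sF\mid V\big)\in\cO(X_H)^H. \]
The exponents of $r$ are orthogonal projections of weights of $V$. Hence they lie in $W_H\nu$ or are shorter than $\nu$. The part of $r|_{X_{L_\nu}}$ of degree $\nu$ is $\beta$. By the argument which gave $\beta\ne0$, the function $e-r$ has no exponent in $W_H\nu$. It has no new exponent of length at least $|\nu|$, and it satisfies the hypothesis of the proposition. After finitely many such steps, no nonzero exponent remains.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:ell}}
We know that $R\subset E$. Let $1_c$ be the identity element of a factor $R_c$ in Lemma \ref{L:charts}. It suffices to show that each $e\in E1_c$ lies in $R_c$. For $b\in\cO(X_H)^H$, put $\mathrm{Tr}(b)=\sum_{\omega\in\Omega}\omega b\in R_c$. Recall that $|\Omega|$ is a unit.

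If $H$ is not elliptic, apply Lemma \ref{L:charts}(d) with $L=H$. So assume that $H$ is elliptic. By Lemma \ref{L:charts}(d), Proposition \ref{P:reduce} provides an $r$ for $e$. Subtracting $\mathrm{Tr}(r)/|\Omega|$, we may assume that $e$ is a function on $\Sigma_H$. Define a pairing on $\C^{\Sigma_H}$ by
\[ \langle b,b'\rangle=\sum_{x\in\Sigma_H}|\Omega_x|\,m(\bar x)\,b(x)b'(x), \]
where $\Omega_x$ is the stabilizer of $x$. For $b,b'\in\mathcal B_H$, Lemma \ref{L:trace} and the inclusion $R\subset E$ give
\[ \langle b,b'\rangle=\mu(\mathrm{Tr}(bb'))\in\Lambda\qquad\text{and}\qquad\langle e,b\rangle=\mu(e\cdot\mathrm{Tr}(b))\in\Lambda. \]

By Lemma \ref{L:charts}(c), the weights of this pairing are unit multiples of those in Proposition \ref{P:selfdual}. So the Gram determinant of $\langle\ ,\ \rangle$ on $\mathcal B_H$ is a unit. As the pairing is integral on $\mathcal B_H$, this lattice is its own dual. The second inclusion above now shows that $e\in\mathcal B_H$. Hence $e=\mathrm{Tr}(e)/|\Omega|\in R_c$. \qed

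\section{\bf Automorphisms of $\C$}\label{S:aut}

In this section we prove (i) of the Main Theorem. Let $a\in\Aut(\C)$. It acts on parameters through the rational structures of $\hG$ and $\SL_2$. It maps $S_\phi$ to $S_{{}^a\phi}$, and ${}^a\rho$ is defined by $\tr{}^a\rho({}^at)=a(\tr\rho(t))$. Since $\cW$ is defined over $\Q$, genericity is preserved by $a$.

The correspondence for $\GL_n$ commutes with $a$ after a twist by $|\det|^{(n-1)/2}$ \cite{He}. The modulus characters of the maximal parabolic subgroups of $G$ are $|\det|^3$ and $|\det|^5$, and $\delta_B^{1/2}$ is rational. For normalized induction from a proper Levi subgroup, we therefore have
\begin{equation}\label{E:ind}
{}^a\,\mathrm{Ind}_P^G(\tau)\cong\mathrm{Ind}_P^G(\tau'),\qquad\text{where }\phi_{\tau'}={}^a\phi_\tau.
\end{equation}

\subsection{\bf Discrete parameters with $S_\phi=1$}
Let $\pi$ be the unique member of the packet; it is generic. If $\pi$ is not supercuspidal, \eqref{E:ind} shows that ${}^a\pi$ has the same cuspidal support as the generic member of $\cL^{-1}({}^a\phi)$. So these two representations are equal.

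Suppose that $\pi$ is supercuspidal. As $S_\phi=1$, the parameter does not factor through $\SL_3$, so $\theta(\pi)$ is supercuspidal. By \cite[Appendix A]{GS2}, $\pi$ is the component at $v$ of an automorphic representation $\Pi$ of $\mathbf G$ which is trivial at infinity, is Steinberg at one place, and has a nonzero $\mathbf G_D$-period. Applying $a$ to the values of automorphic forms, we get ${}^a\Pi$ with the same three properties.

By \cite[\S3.3 and Appendix A]{GS2}, both lift to regular algebraic cuspidal representations of $\GL_7$, with local parameters given by $\std\circ\cL$. Fix $\iota:\C\cong\overline\Q_\ell$ with $\ell\ne p$. The Satake isomorphism for $G_2$ is defined over $\Q$. So the Galois representations attached to $(\Pi,\iota)$ and to $({}^a\Pi,\iota a^{-1})$ agree at almost all places, and are isomorphic. Local-global compatibility at $v$ and Theorem \ref{T:GS}(b), (d) give $\cL({}^a\pi)={}^a\phi$.

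\subsection{\bf Discrete parameters with $S_\phi\ne1$}
Let $1\ne t\in S_\phi$, and let $G'$ be the endoscopic group of $t$. We claim that $a$ takes the transfer factor for $t$ to the transfer factor for ${}^at$. The terms $\Delta_I$, $\Delta_{II}$ and $\Delta_{III}$ of Langlands and Shelstad are built from $\chi$-data and the duality pairings for tori. These are functorial in the field $\C$, and the product is independent of the $\chi$-data. No $\epsilon$-factor enters the Whittaker normalization, since $G$ and $G'$ are split. Finally, $\Delta_{IV}$ is the absolute value of
\[ \prod(\alpha^{1/2}-\alpha^{-1/2}), \]
taken over the positive roots of $G$ which are not roots of $G'$. The half sums of positive roots of $G$ and $G'$ are both characters of the maximal torus. So this product is a regular function invariant under the Weyl group of $G'$. Its values lie in $F$, and $\Delta_{IV}$ is rational. This proves the claim.

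The stable characters of $G'$ also commute with $a$. For $\PGL_3$, the twist by $|\det|$ is rational. For $\SO_4$, they are restricted from $(\GL_2\times\GL_2)/\Gm$, and the product of the two twists is trivial on $\SO_4$. Applying $a$ to Theorem \ref{T:Tak}(b), we get
\[ \sum_{\pi\in\cL^{-1}(\phi)}\tr{}^a\rho_\pi({}^at)\ {}^a\pi=\sum_{\pi'\in\cL^{-1}({}^a\phi)}\tr\rho_{\pi'}({}^at)\ \pi'\qquad(t\neq1). \]
An irreducible character of a nontrivial finite group is nonzero at some $t\ne1$, and is determined by its values at all $t\neq1$. Hence $\cL({}^a\pi)={}^a\phi$ and $\rho_{{}^a\pi}={}^a\rho_\pi$.

\subsection{\bf Non-discrete parameters}
Let $h(\phi)$ be half the length of the cocharacter $z\mapsto\phi(1,\mathrm{diag}(z,z^{-1}))$. It takes finitely many values, and $h({}^a\phi)=h(\phi)$. We argue by descending induction on $h$, for all $a$ at once.

A non-discrete $\phi$ is the parameter of an essentially square-integrable representation $\tau$ of a proper Levi subgroup. The constituents of $\mathrm{Ind}_P^G\tau$ are those of the standard modules of the members of $\cL^{-1}(\phi)$. If $\pi$ is such a constituent, with Langlands exponent $\nu$, then $|\nu|^2+h(\cL(\pi))^2$ depends only on the cuspidal support, by Theorem \ref{T:GS}(b). In a standard module, every constituent other than the Langlands quotient has a strictly shorter exponent. Thus $\cL^{-1}(\phi)$ is obtained from the set of constituents of $\mathrm{Ind}_P^G\tau$ by removing those with $h>h(\phi)$.

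By induction, the set of representations with $h>h(\phi)$ is stable under $\Aut(\C)$. So \eqref{E:ind} shows that $a$ maps $\cL^{-1}(\phi)$ onto $\cL^{-1}({}^a\phi)$. In these packets $\rho_\pi$ is determined by genericity, by Theorem \ref{T:GS}(a). This completes the proof of (i).

\section{\bf Proof of the Main Theorem}

\subsection{\bf Descent to $\Z[1/p]$}
Both $\cR$ and $\End(\cW)$ are rings of functions on $\Phi^{ss}$, and we must show that they coincide. This also gives the uniqueness of $\cL^*$.

Let $r\in\cR$. By (i), its action on $\cW_\C$ commutes with $\Aut(\C)$, so it preserves $\cW_\Q$. By Theorem \ref{T:ell} it preserves $\cW\otimes\overline\Z_\ell$ for all $\ell\ne p$. Hence it preserves $\cW$.

Conversely, let $e\in\End(\cW)$. By Theorem \ref{T:ell}, $e$ is an invariant regular function on $X_{\overline\Z_\ell}$ for all $\ell\ne p$. By (i), it is fixed by $\Aut(\C)$, and so is defined over $\Q$. As $X$ is flat, $e\in\cR$.

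\subsection{\bf Fields, congruences and families}
Write $X$ as a disjoint union of $\hG$-stable affine schemes $X_i$ of finite type. Then $\cR=\prod\cR_i$ and $\cW=\bigoplus\cW_i$. Each $\cW_i$ meets finitely many Bernstein components, so it has bounded depth. For every $\overline\Z[1/p]$-algebra $A$, the module $\cW_i\otimes A$ is therefore finitely generated and projective, with endomorphism ring $\cR_i\otimes A$.

Take $A=K$ as in (ii). The functor $\Hom_G(\cW_i,-)$ gives a bijection from the irreducible quotients of $\cW_i\otimes K$ to the simple $\cR_i\otimes K$-modules. By Seshadri's theorem \cite{Se}, $\cR_i$ is of finite type and its $K$-points are the closed orbits in $X_i(K)$. Together with \S\ref{SS:moduli}, this proves (ii).

In (iii), let $\pi_0$ be an invariant admissible lattice in $\pi$. By projectivity, $\Hom_G(\cW,\pi_0)$ is free of rank one, and its formation commutes with reduction. As $\Hom_G(\cW,-)$ is exact, the reduction has exactly one generic constituent. The ring $\cR$ acts there through the reduction of its character for $\pi$.

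In (iv), $\rho$ meets finitely many $X_i$, and projectivity gives $\Hom_G(\cW,\pi(\rho))=A$. Any irreducible quotient of the fiber at $x$ is generic, with the character of $\cR$ defined by $\rho_x$. By (ii) there is exactly one such representation. It occurs once as a quotient, because its space of maps from $\cW$ is a line. The Main Theorem is proved. \qed

\subsection{\bf Comparison with $\GL_7$}
Over $\C$, a parameter is determined by its composite with $\std$. We end by showing that the analogue for $\cR$ fails. So $\cL^*$ carries more information than the transfer to $\GL_7$ in families.

\begin{prop}\label{P:traces}
If $q-1$ has an odd prime factor $\ell$, then $\cR$ is not generated by the pullbacks of invariant functions on the space of parameters of $\GL_7$.
\end{prop}

\begin{proof}
Choose distinct nontrivial quadratic characters $\chi_1,\chi_2,\chi_3$ of $F^\times$ with product $1$, and independent homomorphisms $\alpha,\beta:F^\times\to\mathbb F_\ell$. Let $A$ be the quotient of $\mathbb F_\ell[x_1,x_2,x_3,y_1,y_2,y_3]$ by $\sum x_i$, $\sum y_i$ and all monomials of degree $3$. Define $\rho\in X(A)$, with values in the torus, by
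\[ t_i\circ\rho=\chi_i\cdot\exp(x_i\alpha+y_i\beta). \]
The representation $\std\circ\rho$ is defined before the two linear relations are imposed. Its class is then unchanged when any one pair $(x_i,y_i)$ changes sign. So the $\GL_7$-invariants take values in the subring spanned by $1$, $x_i^2$, $x_iy_i$ and $y_i^2$. In that subring, the part bilinear in $x$ and $y$ is symmetric.

Choose $w,w'\in W^0$ on which $(\alpha,\beta)$ is $(1,0)$ and $(0,1)$, and on which $(\chi_i)$ is $(1,-1,-1)$ and $(-1,1,-1)$. Consider the $\hG$-invariant $\tr\big(\mathrm m(\rho(w)\otimes\rho(w'))\mathrm m^*\big)$. By \eqref{E:mm}, its bilinear part is $2\sum_{i\ne j}\chi_i(w)\chi_j(w')x_iy_j$ plus a symmetric form. The alternating part of this is $4(x_1y_2-x_2y_1)$, which is nonzero.
\end{proof}

\end{document}
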